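# Absence of Energy Spreading in Strongly Nonlinear Disordered Lattices at Low Energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider chains of purely quartic oscillators with random strengths, coupled through an even power $\lambda\ge 6$. Simulations of these chains have been described by a power law of spreading, obtained from a fractional nonlinear diffusion equation. We prove that this law fails at low energy. For a prescribed excitation of finitely many sites, with probability tending to one as its amplitude decreases, the wave packet never spreads. The motion is almost periodic, and the edge of the packet decays doubly exponentially, with a rate that we determine. The lattice has no linear frequencies. In the proof, each oscillator initially at rest receives its frequency and amplitude from its neighbour.

## 1 Introduction

Whether a non-integrable Hamiltonian system thermalizes has been a delicate question since the experiment of Fermi, Pasta and Ulam. It becomes especially concrete when the unperturbed modes are localized in space, because thermalization then requires a finite excitation to invade an infinite lattice at rest. Simulations of disordered lattices show such an invasion, with subdiffusive growth of the width [1–3]. On the other hand, Johansson, Kopidakis and Aubry [4] argued, for lattices with Anderson-localized linear modes, that small packets typically lie on invariant tori and do not spread.

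Mulansky and Pikovsky [5] organized the numerical evidence for strongly nonlinear lattices by means of a fractional nonlinear diffusion equation (FNDE). They distinguished three classes: (i) equal powers in the local and coupling potentials, (ii) quartic local oscillators with coupling power $\lambda=6,8$, and (iii) harmonic local oscillators. They reported power laws in the first two classes and a slowing down in the third.

The rigorous results known to us concern other settings.

- In class (iii) with quartic coupling, De Roeck, Giacomin, Hannani and Huveneers [6] proved that the maximal local energy almost surely exceeds $\exp(-2(\ln t)^{3/4})$ at large times. This holds at any finite energy, but it does not bound the width.
- For the disordered nonlinear Schrödinger equation, localization has been proved over long finite times, see [7] and its references.
- For rotor and Schrödinger chains in a Gibbs state, transport is absent on all polynomial time scales [8].
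- Localized motions lasting forever were constructed by Fröhlich, Spencer and Wayne [9], Pöschel [10], and Chierchia and Perfetti [11]. There the amplitudes at all sites are chosen in the construction, so a given state that vanishes outside a finite set is not covered.

Here we treat class (ii) for all times, with the initial states used in the simulations. We show that a packet of low energy density $w$ remains localized with high probability. Its on-site energy at distance $\ell$ from the initial support rises to
$$
w^{(\lambda/2-1)^{\ell}(1+o(1))}
$$
and no higher. In particular, the power law of [5] cannot hold as the energy tends to zero.

Several ingredients are classical. We add sites of rapidly decreasing amplitude as in [9, 11], use frequencies as parameters as in [12], and separate fast and slow motions as in Kapitza's averaging [13] and Arnold's theory of proper degeneracy [14]. The new difficulty is that an oscillator at rest has zero frequency, and its amplitude is not at our disposal. We show that the dynamics generates both, on infinitely many time scales, and that the disorder suffices to keep the resulting frequencies nonresonant.

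Section 2 introduces the lattice and the measures of spreading. Section 3 constructs normal forms for growing pieces of the chain. Section 4 contains the theorem and its consequences, and Section 5 returns to the three classes.

## 2 Strongly nonlinear lattices

### 2.1 Hamiltonian

We study
$$
H=\sum_{j\in\mathbb Z}E_j+\frac1\lambda\sum_{j\in\mathbb Z}(q_{j+1}-q_j)^\lambda,\qquad E_j=\frac{p_j^2}{2}+\frac{\omega_j^2q_j^4}{4}, \tag{1}
$$
where $\lambda=2m+2$ and $m\ge2$ is an integer. The $\omega_j\geq 0$ are independent and identically distributed, with a bounded, compactly supported density. This includes both the soft disorder on $[0,1]$ and the hard disorder on $[0.5,1.5]$ of [5]. The vector field is locally Lipschitz on $\ell^\infty$, so bounded solutions are unique.

### 2.2 Scales and initial states

Let $\varepsilon=w^{1/4}$ be the amplitude of the packet, and put $\Lambda=\ln(1/\varepsilon)$. The initial state is independent of the disorder, vanishes outside $[1,L]$, and satisfies
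$$
|q_j(0)|\le\Lambda\varepsilon,\qquad \Lambda^{-2}\varepsilon^2\le|p_j(0)|\le\Lambda\varepsilon^2\qquad(1\le j\le L). \tag{2}
$$
A single-site kick is allowed. Zero positions with Gaussian momenta of variance $\varepsilon^4$ satisfy (2) with probability $1-O(L/\Lambda^2)$.

The *level* $\ell(j)$ of a site is its distance from $[1,L]$. We set
$$
B_n=\{j:\ell(j)\le n\},\qquad \eta_n=\varepsilon^{m^n}.
$$
The Hamiltonian $H_n$ is obtained from $H$ by holding all sites outside $B_n$ at $q=p=0$.

### 2.3 Phenomenology of the edge

The following picture motivates the scales $\eta_n$. An oscillator of amplitude $\eta$ has frequency of order $\eta$. It exerts a force of order $\eta^{2m+1}$ on a resting neighbour, and so gives it a momentum of order $\eta^{2m}$. The averaged coupling also supplies a spring constant of order $\eta^{2m}$.

The neighbour therefore oscillates slowly, with amplitude and frequency both of order $\eta^m$. At this amplitude its own quartic potential is comparable to the spring, so its frequency depends on its own $\omega_j$. The process then repeats one site further out.

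### 2.4 Measures of spreading

Let $\mathcal E$ be the total energy. Let $w_j$ be the fraction of it at site $j$, with each bond shared equally between its ends. In [5], spreading is measured in two ways. One uses the Rényi entropies of $w_j$. The other uses the number of sites whose energy has exceeded a threshold $E_B$, and the geometric mean $\Delta T$ of the time needed to increase this number by one.

The proposed equation for the mean energy density is
$$
\partial_t^\gamma\rho=D_0\,\partial_x(\rho^a\partial_x\rho). \tag{3}
$$
It is invariant under $\rho(x,t)\mapsto b\rho(x,b^{a/\gamma}t)$. For a given initial shape, it therefore predicts that the normalized profile depends on energy and time only through $\mathcal E^{a/\gamma}t$.

## 3 Normal forms for growing packets

Constants are chosen in the following order: a small $\theta>0$ depending only on $m$, then a small $c_0>0$, and finally a small upper bound for $\varepsilon$. We assume $L\le c_0\Lambda/\ln\Lambda$. The constants $C$, and those implied by $\asymp$, never depend on $n$, $L$ or $\varepsilon$.

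We write $K_n$ for a factor $\Lambda^{Cm^n}$. At stage $n$, the notation $X\lesssim Y$ means $X\le K_n^LY$. Since $K_n^L\le\eta_n^{-Cc_0}$, each such factor below is at most $\eta_n^{-\theta/10}$, uniformly in $n$. Norms are sup norms, except for $|k|=\sum|k_j|$ on integer vectors.

### 3.1 Duffing oscillator

Consider the Hamiltonian $\frac12P^2+\frac12cX^2+\frac14gX^4$, with $c,g\ge0$ not both zero. Its orbit through $(x_0,v)\ne0$ has energy $U$, amplitude $A$ and frequency $\nu$. We write the orbit as $X=y(\nu t)$, with $y$ of period $2\pi$.

**Lemma 1.**

(i) $\nu^2\asymp c+\sqrt{gU}$ and $U\asymp\nu^2A^2$. At fixed $c,x_0,v$, we have $\partial\nu/\partial g\asymp A^2/\nu$.

(ii) $\langle y^{2m}\rangle\asymp A^{2m}$. The zero-mean solution of $\nu F'=y^{2m+1}$ satisfies $|F|\le CA^{2m+1}/\nu$ and $|F(0)|\asymp A^{2m}|v|/\nu^2$.

(iii) There is $s_*>0$ with the following property. Let $(c,x_0,v,\nu)$ vary in the complex domain by at most $s\le s_*$ in the units $(\nu^2,A,\nu A,\nu)$. Then $g$ is a holomorphic function of these parameters, and changes by at most $Cs\nu^2/A^2$.

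There are also action–angle variables $(I,\psi)$, holomorphic in the parameters and in $|I|<s_*\nu A^2$, $|\mathrm{Im}\,\psi|<s_*$, which place $(x_0,v)$ at $I=\psi=0$. In these variables $|X|\le CA$, $|P|\le C\nu A$, and the Hamiltonian is $U+\nu I+O(I^2/A^2)$. The shift $\psi\mapsto\psi+\pi$ reverses the sign of $(X,P)$.

*Proof.* Put $b=gA^2/2$. Then $\dot X^2=(A^2-X^2)(c+b+gX^2/2)$, so
$$
\frac{2\pi}{\nu}=4\int_0^{\pi/2}\frac{d\alpha}{\sqrt{c+b+b\sin^2\alpha}},\qquad b^2+cb=gU .
$$
Hence $\nu^2\asymp c+b$ and $\partial_b\nu\asymp1/\nu$. Since $U\le\partial_g(gU)\le2U$, we also have $\partial_gb\asymp A^2$. This gives (i).

Next, $|\dot X|\asymp\nu\sqrt{A^2-X^2}$, which gives the mean and the upper bound in (ii). By symmetry, $F$ vanishes at the turning points. Thus
$$
|F(0)|\asymp\frac1\nu\int_{|x_0|}^A\frac{X^{2m+1}\,dX}{\sqrt{A^2-X^2}}\asymp\frac{A^{2m}\sqrt{A^2-x_0^2}}{\nu}\asymp \frac{A^{2m}|v|}{\nu^2}.
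$$

For (iii), rescale to $A=\nu=1$. The data then range over a compact family of periodic orbits, on which $\partial_g\nu\asymp1$. Analytic dependence and the implicit function theorem give uniform domains and bounds. We measure the angle from the half-line $X=0$, $P>0$, and subtract its value at $(x_0,v)$. This fixes the variables uniquely for real data. ∎

### 3.2 Inductive statement

Define
$$
\delta_n=\eta_n^{1+\theta},\quad h_n=\eta_n^{1+2\theta},\quad r_n=\eta_n^{3+2\theta},\quad N_n=(2m)^n\Lambda^2,
$$
$$
s_n=\tfrac14s_*(1+2^{-n}),\qquad \sigma_n=s_n-s_{n+1},\qquad D_n=\{|J|<r_n,\ |\mathrm{Im}\,\phi|<s_n\}.
$$
The variables $J,\phi$ have $|B_n|=L+2n$ components. Both $(2N_n+1)^{|B_n|}$ and $(C/\sigma_n)^{|B_n|}$ are $\lesssim1$.

For a frequency vector $\Omega$, put
$$
\partial=\Omega\cdot\partial_\phi,\qquad \partial^{-1}f=\sum_{0<|k|\le N_n}\frac{f_k\,e^{ik\cdot\phi}}{ik\cdot\Omega}.
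$$
If these denominators have modulus at least $\delta_n$, then
$$
|\partial^{-1}f|\lesssim|f|/\delta_n,\qquad \partial\,\partial^{-1}f=f-\langle f\rangle-f^>. \tag{4}
$$
The estimate holds on any strip, including the real torus, because it holds term by term. The Fourier tail $f^>$ is at most $\eta_n^{10m}|f|$ on a strip narrower by a fixed fraction of $\sigma_n$, because $\sigma_nN_n\asymp\Lambda\ln(1/\eta_n)$.

**Proposition 2.** There are decreasing events $G_n$, each depending only on $(\omega_j)_{j\in B_n}$, such that
$$
\mathbb P(G_{n-1}\setminus G_n)\le\eta_n^{\theta/2}+\sum_{\ell(j)=n}\mathbb P(\omega_j<2^{-n}\Lambda^{-2}), \tag{5}
$$
where $G_{-1}$ is the whole space. On $G_n$, the $\omega_j$ of level $n$ are at least $2^{-n}\Lambda^{-2}$, and a random vector $\Omega^{(n)}\in\mathbb R^{B_n}$ is defined. Let $\mathcal O_n$ be the complex $h_n$-neighbourhood of its set of values.

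There are functions $g_j(\Omega)$ with $g_j(\Omega^{(n)})=\omega_j^2$, and symplectic maps $\Phi_n(J,\phi;\Omega)$. They are holomorphic on $D_n\times\mathcal O_n$ and real for real arguments. With $\eta=\eta_n$, and with $H_n$ evaluated at $\omega_j^2=g_j(\Omega)$, the following hold.

**(a)** $|k\cdot\Omega|\ge\delta_n$ for $0<|k|\le N_n$ and $\Omega\in\mathcal O_n$.

**(b)** $\Phi_n(0,0)$ is the initial state. Shifting all angles by $\pi$ reverses the sign of $\Phi_n$. Moreover,
$$
H_n\circ\Phi_n=\mathrm{const}+\Omega\cdot J+Q(J)+R(J,\phi),\qquad |Q|\le\eta^4,\quad |R|\le\eta^{6m},
$$
and $Q$ vanishes to second order at $J=0$.

**(c)** At each site of level $n$, we have $|q_j\circ\Phi_n|\le\eta^{1-\theta}$ and $|p_j\circ\Phi_n|\le\eta^{1.9}$. On $G_n$, such a site has a Duffing orbit $y_j$ for which $A_j/\eta$, $\nu_j/\eta$ and $|v_j|/\eta^2$ lie in $[K_n^{-1},K_n]$. At $\Omega=\Omega^{(n)}$ and for real $\phi$,
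$$
|\Omega_j-\nu_j|\le\eta^{1.3},\qquad |q_j\circ\Phi_n(0,\phi)-y_j(\phi_j)|\le\eta^{1.3},\qquad |p_j\circ\Phi_n(0,\phi)|\le K_n\eta^2 .
$$
For $n=0$, in addition, $|E_j\circ\Phi_0(0,\phi)-E_j(0)|\le\eta^{4.3}$.

**(d)** The law of $\Omega^{(n)}$, restricted to $G_n$, has density at most $2^{n+1}\prod_{j\in B_n}K_{\ell(j)}/\eta_{\ell(j)}$.

**(e)** For $n\ge1$, the $B_{n-1}$-components of $\Phi_n(J,\phi)$ equal $\Phi_{n-1}(J',\phi')$ at a point of $D_{n-1}$ with $|J'|\le\eta_{n-1}^5$ and $|\phi_j'-\phi_j|\le\eta^{0.3}$. Also $|\Omega_j^{(n)}-\Omega_j^{(n-1)}|\le\eta^{1.3}$ for $j\in B_{n-1}$.

The proof occupies the rest of this section. In Sections 3.3–3.5 we assume the statement at stage $n$, write $\eta=\eta_n$, and prepare stage $n+1$. The preparation of stage $0$ is given at the end of Section 3.5. Sections 3.6 and 3.7 complete a prepared stage.

### 3.3 Excitation of a new oscillator

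Let $(x,p)$ belong to one of the two sites of level $n+1$, and let $q$ be the position of its inner neighbour. Sums $\sum_\pm$ run over the two ends of the packet. Then
$$
H_{n+1}=H_n+\sum_\pm\Big[\frac{p^2}2+\frac{gx^4}4+\frac{(q-x)^\lambda-q^\lambda+x^\lambda}{\lambda}\Big].
$$
For now, the two new values of $g$ are bounded complex parameters. We denote by $O_\alpha$ any quantity bounded by $\eta^{\alpha-C'\theta}$, where $C'$ depends only on $m$.

We work where $x=O_m$, $p=O_{2m}$ and $J=O_{3m}$. Put $Y(\phi)=q\circ\Phi_n(0,\phi)=O_1$. By (b), (c) and the Schwarz lemma,
$$
q\circ\Phi_n-Y=O_{3m-2},\qquad Q=O_{6m-2}.
$$
Expansion in $x$ gives
$$
H_{n+1}=\mathrm{const}+\Omega\cdot J+\sum_\pm\Big[\frac{p^2}2+\frac{gx^4}4-xY^{2m+1}+\frac{2m+1}2x^2Y^{2m}\Big]+O_{5m-1}. \tag{6}
$$
The largest omitted term is $x^3Y^{2m-1}$. The symmetry in (b) implies $\langle Y^{2m+1}\rangle=0$, so there is no static force.

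Using (a) and (4), define
$$
S_1=\partial^{-1}Y^{2m+1}=O_{2m},\qquad S_2=\partial^{-1}S_1=O_{2m-1},
$$
$$
S_3=\tfrac{2m+1}2\,\partial^{-1}Y^{2m}=O_{2m-1},\qquad S_4=\tfrac12\,\partial^{-1}(S_1^2)=O_{4m-1}.
$$
Leave $\phi$ unchanged and substitute
$$
\begin{aligned}
x&=X+S_2,\qquad p=P+S_1-2xS_3,\\
J&=I+\sum_\pm\big(x\,\partial_\phi S_1-x^2\partial_\phi S_3-\partial_\phi S_4-P\,\partial_\phi S_2\big).
\end{aligned} \tag{7}
$$
This map is symplectic, being the composition of the shears generated by $xS_1-x^2S_3-S_4$ and by $PS_2$. It sends the domain
$$
|X|\le\eta^{m-\theta},\quad |P|\le\eta^{2m-\theta},\quad |I|\le2\eta^{3m},\quad |\mathrm{Im}\,\phi|<s_n-\sigma_n/2
$$
into the region where (6) holds.

We have $p^2/2=P^2/2+PS_1+S_1^2/2+O_{5m-1}$. By (4), the new terms in $\Omega\cdot J$ cancel $PS_1$, the term $-xY^{2m+1}$, and the oscillating parts of $S_1^2/2$ and of the $x^2$ term, up to Fourier tails. Replacing $x$ by $X$ in the remaining potential costs $O_{5m-1}$. Therefore
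$$
H_{n+1}=\mathrm{const}+\Omega\cdot I+\sum_\pm\Big[\frac{P^2}2+\frac{c'X^2}2+\frac{gX^4}4\Big]+O_{5m-1},\qquad c'=(2m+1)\langle Y^{2m}\rangle. \tag{8}
$$

The initial state has $x=p=0$ and $J=\phi=0$. In the new variables it has
$$
X=x_0':=-S_2(0),\qquad P=v':=-S_1(0),\qquad I=O_{4m-1}.
$$
We translate $I$ so that its initial value is zero. The new site is assigned the Duffing orbit with data $(c',g,x_0',v')$. Only $g$ depends on the disorder at that site.

### 3.4 Scaling of amplitudes and frequencies

Work on $G_n$. Let $y,A,\nu,v,F$ refer to the inner neighbour, whose angle is $\phi_j$, and put $u=|v|/\nu^2$. By (c) and (4), on the real torus,
$$
c'=(2m+1)\langle y^{2m}\rangle+O_{2m+0.3},\qquad S_1=F(\phi_j)+O_{2m+0.3}. \tag{9}
$$
By Lemma 1(ii) and (c), both $\langle y^{2m}\rangle$ and $|F(0)|$ are at least $\eta^{2m}/K_n$. The errors in (9) are thus negligible, and
$$
c'\asymp A^{2m},\qquad |v'|\asymp uA^{2m}.
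$$
Since $x_0'=O_{2m-1}$, the energy of the new orbit is $\asymp v'^2$. With $g=\omega^2$, Lemma 1(i) now gives the recursion
$$
\nu'^2\asymp A^{2m}(1+\omega u),\qquad u'\asymp\frac{u}{1+\omega u},\qquad A'\asymp u'\nu'. \tag{10}
$$

At level $0$ we take $c=0$ and the orbit through $(q_j(0),p_j(0))$. If $\omega_j\ge\Lambda^{-2}$, then (2) shows that the logarithms of $u$, $A/\varepsilon$ and $\nu/\varepsilon$ are $O(\ln\Lambda)$.

Since $\omega$ is bounded, (10) gives $|\ln u'|\le|\ln u|+C$. Hence $|\ln u|\le C(n+\ln\Lambda)$ at level $n$, and
$$
|\ln(A'/A^m)|+|\ln(\nu'/A^m)|\le C(n+\ln\Lambda).
$$
The series $\sum_n m^{-n}(n+\ln\Lambda)$ is $O(\ln\Lambda)$. It follows that $A'/\eta_{n+1}$, $\nu'/\eta_{n+1}$ and $|v'|/\eta_{n+1}^2$ lie in $[K_{n+1}^{-1},K_{n+1}]$.

The constant in this bound comes only from (2) and (10). The earlier bound was used only to neglect errors, so the constant does not deteriorate in the induction.

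Finally, for $\omega\ge2^{-n-1}\Lambda^{-2}$, Lemma 1(i) yields
$$
\partial\nu'/\partial\omega\ge\eta_{n+1}/K_{n+1}. \tag{11}
$$

### 3.5 Frequencies as parameters

Restrict to the part of $G_n$ where both new $\omega$'s are at least $2^{-n-1}\Lambda^{-2}$, and put $\tilde\Omega=(\Omega^{(n)},\nu'_-,\nu'_+)$.

Let $\tilde\Omega$ move by at most $4h_{n+1}$ in the complex domain. The functions $c',x_0',v'$ are holomorphic on $\mathcal O_n$, and $h_{n+1}/h_n\le\eta^{m-1}$. By Cauchy's estimate they change by $O_{m-1}$ in the units of Lemma 1(iii). The relative change of $\nu'$ is $\lesssim\eta_{n+1}^{2\theta}$.

Lemma 1(iii) therefore applies. It expresses each new $g$ as a holomorphic function of $\tilde\Omega$, varying by at most $\eta_{n+1}^\theta$. At real points this function is positive, and it is unique by the monotonicity of $\nu'$ in $g$. The local definitions consequently agree on overlaps.

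Introduce the action–angle variables of the two new orbits. Call the full set of variables $(J,\phi)$, and **rename $n+1$ as $n$**. Since $5m-1\ge4.5m$, equation (8) becomes
$$
H_n=\mathrm{const}+\tilde\Omega\cdot J+Q_0(J)+f(J,\phi),\qquad |Q_0|\lesssim\eta_n^{-2}|J|^2,\quad |f|\le\eta_n^{4.4}. \tag{12}
$$
This holds for $|J|<4r_n$ and $|\mathrm{Im}\,\phi|<s_n+\sigma_n$, on the $4h_n$-neighbourhood of the values of $\tilde\Omega$. The initial state is at $(0,0)$.

The sign symmetry is preserved. Indeed, under the shift of all angles by $\pi$, the functions $S_1,S_2$ are odd and $S_3,S_4$ are even.

To prepare stage $0$, apply Lemma 1 at all $L$ sites, restricting to $\omega_j\ge\Lambda^{-2}$ and putting $\tilde\Omega_j=\nu_j$. Then $f$ is the coupling energy, which is $\lesssim\varepsilon^\lambda$. Thus (12) holds for $n=0$ as well, and so does the analogue of (11).

### 3.6 Probability of resonances

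From now on $\eta=\eta_n$. Define $G_n$ by the restrictions just made, together with
$$
|k\cdot\tilde\Omega|\ge3\delta_n\qquad\text{for }0<|k|\le N_n .
$$

Conditionally on the disorder at lower levels, the new frequencies are independent. By (11), each has density at most $K_n/\eta_n$ on the restricted event. Together with (d) at the previous stage, this bounds the density of $\tilde\Omega$ by $2^n\prod_jK_{\ell(j)}/\eta_{\ell(j)}$. By (c) and (e), its values lie in the box $|\tilde\Omega_j|\le K_{\ell(j)}\eta_{\ell(j)}$.

Fix $k$, and integrate first over a coordinate with $k_j\ne0$. The probability that $|k\cdot\tilde\Omega|<3\delta_n$ is at most
$$
2^n\,\frac{6\delta_n}{\eta_n}\prod_{j\in B_n}K_{\ell(j)}^2\lesssim\eta^\theta .
$$
The number of vectors $k$ is $\lesssim1$, so (5) follows. On the $4h_n$-neighbourhood of the retained values, all denominators have modulus at least $2\delta_n$, since $4h_nN_n\le\delta_n$.

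### 3.7 Averaging over all angles

Suppose that, up to a constant,
$$
H_n=\tilde\Omega\cdot J+Q(J)+f,\qquad |Q|\lesssim\eta^{4+4\theta},\quad |f|\le\mu\le\eta^{4.4}.
$$
This is true in (12). Put $\chi=\partial^{-1}f$, using the frequency $\tilde\Omega$, and let $\mathcal X^t$ be the Hamiltonian flow of $\chi$. The map $\mathcal X^1$ replaces $Q$ by $Q+\langle f\rangle$, and replaces $f$ by
$$
f^>+\int_0^1\big\{Q+f-(1-t)(f-\langle f\rangle-f^>),\ \chi\big\}\circ\mathcal X^t\,dt .
$$

Let $M=\lceil12m/\theta\rceil$. Reduce the action radius by $r_n/M$ and the strip by $\sigma_n/(2M)$. By (4) and Cauchy's estimates, the displacements of $\phi$ and $J/r_n$ are
$$
\lesssim\frac{\mu}{\delta_nr_n}=\mu\,\eta^{-4-3\theta}.
$$
They are smaller than the margins, so the flow is well defined. The new perturbation is $\lesssim\eta^{4+4\theta}\mu/(\delta_nr_n)=\eta^\theta\mu$, and hence at most $\eta^{\theta/2}\mu$.

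After $M$ steps the perturbation is at most $\eta^{6m}$. The total displacement of $\phi$ and $J/r_n$ is at most $\eta^{0.35}$, and $|Q-Q_0|\le2\eta^{4.4}$. Every generator is invariant under the shift of all angles by $\pi$, so the symmetry persists.

The initial state is now at a point $(J_*,\phi_*)$, holomorphic in $\tilde\Omega$, with $|J_*|/r_n\le\eta^{0.35}$ and $|\phi_*|\le\eta^{0.35}$. Translate this point to the origin, and remove the constant and linear parts of $Q$. The remaining part is at most $\eta^4$ on $D_n$. The frequency becomes
$$
\Omega=\tilde\Omega+\nabla Q(J_*),\qquad |\nabla Q(J_*)|\le\eta^{1.3}. \tag{13}
$$
This defines $\Omega^{(n)}$.

The correction in (13) is much smaller than $h_n$. By Cauchy's estimate, its derivative in $\tilde\Omega$ has norm at most $\eta^{1/4}$ on the $3h_n$-neighbourhood. Two points with the same image are within $2\eta^{1.3}$ of each other, so this derivative bound makes (13) injective on the $2h_n$-neighbourhood. The contraction principle gives a holomorphic inverse on $\mathcal O_n$, and the real Jacobian is at least $1/2$.

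We use $\Omega$ as the parameter, and let $\Phi_n$ be the composition of all the maps above. This proves (a), (b) and (d).

For (e), note that (7) gives old actions of size $\eta_{n-1}^{3m-C'\theta}\le\eta_{n-1}^5$ and leaves the old angles unchanged. These angles then move by at most $2\eta^{0.35}$, and the frequencies change according to (13).

For (c), the complex bounds follow from (7) and Lemma 1(iii), and the sizes of $A_j,\nu_j,v_j$ were obtained in Section 3.4. At $J=0$, the Duffing variables satisfy $|I|\le2\eta^{0.35}r_n$ and $|\psi-\phi_j|\le2\eta^{0.35}$. Hence $|X-y_j(\phi_j)|\lesssim\eta^{1.35}$. Also $|S_2|\le\eta^{1.4}$, because $2m-1\ge1.5m$. This proves the estimate of $q_j$.

The real bound on $p_j$ follows from (7), (9) and Lemma 1(ii),(iii). At stage $0$ the terms $S_i$ are absent, and the energy estimate follows from $E_j=E_j(0)+\nu_jI+O(I^2/A_j^2)$. This completes the proof of Proposition 2. ∎

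## 4 Results

### 4.1 Nonlinear oscillators, nonlinear coupling

**Theorem 3.** Let $\lambda=2m+2\ge6$. There are $c_0,C,\varepsilon_0>0$, depending only on $\lambda$ and the law of the disorder, with the following property. Let $\varepsilon<\varepsilon_0$ and $1\le L\le c_0\Lambda/\ln\Lambda$, and fix any initial state satisfying (2). Then, with probability at least $1-C/\Lambda$, the solution of (1) satisfies:

1. It is almost periodic. It has the form $Z(\Omega t)$, where $\Omega\in\mathbb R^{\mathbb Z}$ and $Z$ is continuous on $\mathbb T^{\mathbb Z}$.
2. At each initially excited site,
$$
\sup_{t\in\mathbb R}|E_j(t)-E_j(0)|\le\varepsilon^{4.2}.
$$
3. At each site of level $\ell\ge1$,
$$
(\Lambda^{-C}\varepsilon^4)^{m^\ell}\le\sup_{t\geq 0}E_j(t)\le(\Lambda^{C}\varepsilon^4)^{m^\ell},\qquad (\Lambda^{-C}\varepsilon)^{m^\ell}\le\Omega_j\le(\Lambda^{C}\varepsilon)^{m^\ell}.
$$

If the $\omega_j$ are bounded away from zero, the probability is at least $1-\varepsilon^{c_0}$.

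*Proof.* By (5), the event $G=\bigcap_nG_n$ fails with probability at most
$$
2\varepsilon^{\theta/2}+\sum_j\mathbb P\big(\omega_j<2^{-\ell(j)}\Lambda^{-2}\big).
$$
The sum is $O(L/\Lambda^2)$. It vanishes for small $\varepsilon$ if the disorder is bounded away from zero. We work on $G$.

Put $Z_n(\phi)=\Phi_n(0,\phi|_{B_n};\Omega^{(n)})$. For $n>\ell$, iteration of (e) shows that the $B_\ell$-components of $Z_n(\phi)$ equal $\Phi_\ell(J',\phi')$, where $|J'|\le\eta_\ell^5$ and $|\phi'-\phi|\le2\eta_\ell^{0.6}$.

By (c) and (e), all coordinates of $\Phi_\ell$ are bounded by $1$ on $D_\ell$. Cauchy's estimate gives $|Z_n-Z_\ell|\le\eta_\ell^{1/2}$ on $B_\ell$. Each coordinate of $Z_n$ therefore converges uniformly to a continuous limit, which defines $Z$. At a site of level exactly $\ell$, the sharper bounds in (c) give
$$
|q_j\circ Z-q_j\circ Z_\ell|\le\eta_\ell^{1.4},\qquad |p_j\circ Z-p_j\circ Z_\ell|\le\eta_\ell^{2.4}. \tag{14}
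$$
By (c) and (e), $\Omega_j^{(n)}$ converges to a limit $\Omega_j$ with $|\Omega_j-\nu_j|\le2\eta_{\ell(j)}^{1.3}$.

Let $z_n(t)$ be the solution of $H_n$ with the given initial state. In the chart $\Phi_n$ it starts at $(0,0)$ and obeys
$$
\dot J=-\partial_\phi R,\qquad \dot\phi=\Omega^{(n)}+\nabla Q+\partial_JR .
$$
By (b), for $|t|\le1/\eta_n$ it remains in the chart, with $|J|\le\eta_n^{6m-2}$ and $|\phi-\Omega^{(n)}t|\le\eta_n^5$. For each fixed $t$, it follows that $z_n(t)\to Z(\Omega t)$ in every coordinate.

The coordinates are uniformly bounded, and each equation of motion involves only three sites. We may therefore pass to the limit in the integrated equations. By uniqueness, $Z(\Omega t)$ is the solution of the infinite chain. This proves statement 1.

Statement 2 and the upper energy bound in statement 3 follow from (c) and (14). These also give
$$
|q_j(t)-y_j(\Omega_jt)|\le2\eta_{\ell(j)}^{1.3}\qquad\text{for all }t.
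$$
Since $\Omega_j>0$, the position $|q_j|$ reaches at least $A_j/2$. The lower energy bound follows from $A_j\ge\eta_\ell/K_\ell$ and $\omega_j\ge2^{-\ell}\Lambda^{-2}$. The frequency bounds follow from those on $\nu_j$. ∎

### 4.2 Implications for spreading in lattices

**Entropies and moments.** On the event of Theorem 3, the bond energies and the energies outside $[1,L]$ sum to at most $\Lambda^C\varepsilon^6$. Also $\mathcal E\ge\Lambda^{-4}\varepsilon^4/2$. Therefore
$$
\sup_t\sum_j|w_j(t)-w_j(0)|\le\varepsilon^{0.1}. \tag{15}
$$
By statement 3, all spatial moments and all Rényi entropies of positive order, including that of the participation number, remain bounded in time.

**Excitation times.** Fix a threshold $0<E_B<\varepsilon^5$. By statement 3, the number of sites that are ever excited is
$$
L+2\log_m\frac{\ln E_B}{\ln w}+O(1),\qquad w=\varepsilon^4 .
$$
Including the bond energies affects only the $O(1)$ term. Beyond this size the passage time is infinite with probability close to one, so its geometric mean $\Delta T$ is infinite too.

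**The diffusion equation.** Fix $L$ and take Gaussian initial momenta. Any spreading solution of (3) predicts that a fixed positive fraction of the energy leaves the initial support by a time of order $\mathcal E^{-a/\gamma}$. By (15) and the probability bound, the ensemble mean of this fraction is at most $C/\Lambda$ at all times, and so tends to zero with $\mathcal E$. No choice of $\gamma$, $a$ and $D_0$ can describe class (ii) in this limit.

## 5 Conclusions

We have shown that chains of disordered quartic oscillators confine typical small packets forever, although they have no linear frequencies. The three classes of [5] now stand as follows.

(i) For equal local and coupling powers, lowering the energy only rescales time. The hierarchy $\eta\mapsto\eta^m$ is then absent, and our argument does not apply.

(ii) For quartic oscillators with any even $\lambda\ge6$, under both soft and hard disorder, the proposed energy scaling is false in the low-energy limit. With probability tending to one the packet stops, and its edge decays doubly exponentially with rate $\lambda/2-1$.

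(iii) For harmonic oscillators with quartic coupling, a power-law decay of the maximum was excluded in [6]. That result allows arbitrary energy. Ours requires low energy, but controls the entire profile.

The theorem has definite limits. We give no numerical value of $\varepsilon_0$, and we do not dispute the spreading measured at the energies of [5]. Nothing is proved about the exceptional realizations, or about packets that start at high energy and become dilute by spreading. For the latter, numerical work suggests that chaos persists [15], and their long-time law remains open.
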